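\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{examp}[thm]{Example}

\title{\textsc{Milnor Fiber Determinacy via Artin Algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
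\maketitle

\begin{abstract}
We prove that the Milnor fibration of a holomorphic function germ, with critical locus of any dimension, is determined by a finite-dimensional algebra. This is the quotient of the Jacobian algebra by the $k$th power of its maximal ideal, for any $k$ exceeding the multiplicities of the components of the normal cone to the critical locus. The bound on $k$ is sharp. A model of the fibration can be built from the algebra by solving linear equations, and we give a closed formula in terms of the algebra for the Lefschetz numbers of all iterates of the monodromy. In particular, the scheme-theoretic critical locus determines the Milnor fiber, which answers a question of Hof.
\end{abstract}

\section{Introduction} \label{sec:intro}

Let $\cO = \bC\{x_0, \ldots, x_n\}$, with maximal ideal $\fm$. By a \textbf{singular germ} we mean a nonzero $f \in \fm^2$. Such a germ has a \textbf{Milnor fibration} \cite{Mil}, whose fiber is the part of a nearby level set of $f$ lying in a small ball. It also has a \textbf{critical locus} $\Sigma_f$, the possibly non-reduced space germ cut out by the Jacobian ideal $J_f$. When $\Sigma_f$ is a point, the two are closely linked: the fiber is a bouquet of $\mu$ spheres, where $\mu = \dim_\bC \cO/J_f$.

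When $\Sigma_f$ has positive dimension, much less is known. Its dimension bounds the connectivity of the fiber \cite{KM}, and the L\^e numbers give the Euler characteristic and bound the Betti numbers \cite{Mas}, but these data do not determine the fiber. In \cite{Hof}, Hof asked whether the Milnor fiber can be computed from the scheme $\Sigma_f$ alone. As evidence, he proved that the smooth fiber is preserved by deformations along which the \textbf{normal cone} to the critical locus is flat. His theorem compares nearby members of a given family. It does not compare two germs with isomorphic critical loci, or extract the fiber from $\Sigma_f$.

We show that the answer to Hof's question is yes, and that a finite part of $\Sigma_f$ is enough. For $k \ge 1$, consider the Artin algebra
$$A_k(f) := \cO/(J_f + \fm^k).$$
The normal cone tells us how large $k$ must be. Let $\kappa(f)$ be the largest multiplicity of an irreducible component of the normal cone to $\Sigma_f$ (Definition \ref{def:kappa}). This is a positive integer for every singular germ, and it equals $\mu$ in the isolated case. Write $B_r \subset \bC^{n+1}$ and $D_\delta \subset \bC$ for the open ball and disk of the indicated radii. In Section \ref{sec:det} we prove:

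\begin{thm} \label{thm:det}
Let $f, g \in \cO$ be singular germs and $k > \kappa(f)$ an integer. Suppose that $A_k(f) \cong A_k(g)$ as $\bC$-algebras.
\begin{enumerate}[label=(\roman*)]
\item If also $k > \kappa(g)$, then the Milnor fibrations of $f$ and $g$ are fiber diffeomorphic.
\item Whatever the value of $\kappa(g)$, for every real $q > k$ close enough to $k$ and every $r > 0$ small enough relative to $q$, the map
$$g: B_r \cap g^{-1}(\partial D_{r^q}) \to \partial D_{r^q}$$
is a smooth locally trivial fibration, fiber diffeomorphic to the Milnor fibration of $f$.
\end{enumerate}
\end{thm}

There is no restriction on $n$, on the dimension or structure of the critical loci, or on the transversal types, and the germs need not be reduced. The inequality $k > \kappa(f)$ cannot be weakened (Example \ref{ex:sharp}).

Part (ii) makes the theorem constructive. Given only the algebra $A_k(f)$, one finds a suitable polynomial $g$ of degree at most $k$ by solving linear equations. The Milnor fiber of $f$ is then the semialgebraic set $\{|x| < r,\ g(x) = r^q\}$ (Corollary \ref{cor:rebuild}).

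For the monodromy zeta function one can dispense with $g$ altogether. Let $T$ be the monodromy on the cohomology of the Milnor fiber $F_f$, and let
$$\Lambda(T^j) := \sum_i (-1)^i \tr\big(T^j \mid H^i(F_f; \bQ)\big)$$
be the \textbf{Lefschetz numbers} of its iterates. Knowing these for all $j \ge 1$ is equivalent to knowing the zeta function. For $j \ge 1$ and $k \ge 2$, put $a = \lceil j/k \rceil$ and define the subalgebra
$$R_{j,k} := \bC \oplus \bigoplus_{a \le i \le j-a} \bC\, t^i \ \subseteq\ \bC[t]/(t^{j-a+1}).$$
The local homomorphisms from one Artin local $\bC$-algebra $A$ to another $R$ form an affine scheme $\Hom(A, R)$. It has a distinguished point $0$, the homomorphism which kills the maximal ideal. Like every finite-type scheme over $\bC$, it carries an integer-valued \textbf{Behrend function} $\nu$, defined by its normal cone. In Section \ref{sec:mon} we prove:

\begin{thm} \label{thm:mon}
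Let $f \in \cO$ be a singular germ and $k > \kappa(f)$. Then, for every $j \ge 1$,
$$\Lambda(T^j) = 1 - (-1)^{(n+1)(j-1)}\, \nu_{\Hom(A_k(f),\, R_{j,k})}(0).$$
For arbitrary $k \ge 2$, the same formula holds for $1 \le j \le k$.
\end{thm}

The right-hand side involves only the abstract algebra $A_k(f)$ and the parity of $n$. We do not obtain a closed formula of this kind for the individual Betti numbers; these are recovered from $A_k(f)$ through the model of Theorem \ref{thm:det}(ii).

Section \ref{sec:prelim} collects the definitions and published results that we use. Section \ref{sec:lem} proves the estimates on which both theorems rest, and Sections \ref{sec:det} and \ref{sec:mon} complete the proofs. Section \ref{sec:cons} derives consequences for critical loci, singular loci and homogeneous polynomials. Section \ref{sec:comp} discusses earlier work and the sources of our methods, and Section \ref{sec:ex} gives examples.

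\section{Preliminaries and References} \label{sec:prelim}

\subsection{Normal Cones and Behrend Functions}

The \textbf{multiplicity} of an irreducible component of a Noetherian scheme is the length of the local ring at its generic point.

\begin{defn} \label{def:kappa}
For a singular germ $f$, the normal cone to $\Sigma_f$ is $\Spec \gr_{J_f} \cO$, where $\gr_{J_f} \cO = \bigoplus_{i \ge 0} J_f^i/J_f^{i+1}$. We let $\kappa(f)$ be the largest multiplicity of one of its irreducible components.
\end{defn}

This number does not depend on the coordinates. If $\Sigma_f$ is a point, the partial derivatives form a regular sequence, so the cone is $\Sigma_f \times \bC^{n+1}$ and $\kappa(f) = \mu$.

We use the standard characterizations of \textbf{integral closure} \cite{LT}. Two nonzero ideals of $\cO$ have the same integral closure if and only if the norms of their generating tuples are comparable, up to constant factors, near the origin. In that case they have the same normalized blowup and generate the same invertible ideal on it.

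Let $Z$ be a closed subscheme of a smooth complex variety, with normal cone $p: C \to Z$. Its Behrend function is
$$\nu_Z = \sum_{C'} (-1)^{\dim p(C')} \mult(C')\, \Eu_{p(C')},$$
where $C'$ runs over the irreducible components of $C$ and $\Eu$ is the local Euler obstruction.

\begin{prop}[{\cite[Section 1]{Beh}, \cite{PP}}] \label{prop:behrend}
The function $\nu_Z$ depends only on the scheme $Z$. If $Z$ is the critical locus of a polynomial $W$ on $\bC^d$ and $0 \in Z$, then
$$\nu_Z(0) = (-1)^d \big(1 - \chi(F_W)\big).$$
Here $F_W$ is the Milnor fiber of $W$ at $0$, which is empty if $W$ is constant.
\end{prop}

To be explicit about $\Hom(A, R)$, its points over a $\bC$-algebra $S$ are the homomorphisms $A \to R \otimes_\bC S$ which send $\fm_A$ into $\fm_R \otimes_\bC S$. If $A = \cO/I$, it is the subscheme of the affine space $\fm_R^{\oplus(n+1)}$ consisting of the tuples on which every element of $I$ vanishes.

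\subsection{Tubes and the Milnor Fibration}

For $g \in \fm$ and small $r, \delta > 0$, we call the map
$$\cT_g(r, \delta): B_r \cap g^{-1}(\partial D_\delta) \to S^1, \qquad x \mapsto g(x)/\delta,$$
a \textbf{tube} of $g$. If $g \ne 0$ and $0 < \delta \ll r \ll 1$, it is a smooth locally trivial fibration, the Milnor fibration of $g$. Up to \textbf{fiber diffeomorphism}, meaning diffeomorphism over $S^1$, it is independent of the radii and of the coordinates \cite{Mil, LNS}. If $g$ is a weighted homogeneous polynomial with positive weights, its Milnor fiber is homotopy equivalent to the affine variety $g^{-1}(1)$ \cite[Section 9]{Mil}.

We write $\nabla g$ for the vector of partial derivatives and define the \textbf{Milnor set}
$$M(g) := \{x \mid g(x) \ne 0,\ \overline{\nabla g(x)} \in \bC x\}.$$
If $g(x) \ne 0$ and $x \notin M(g)$, then the level set of $g$ through $x$ is smooth at $x$ and transverse there to the sphere of radius $|x|$. We will produce fibrations by applying Ehresmann's theorem for manifolds with boundary in closed balls and then discarding the boundary.

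We also use standard properties of bounded subanalytic sets and maps \cite{DM}: curve selection, existence of subanalytic sections, and $C^1$ cell decomposition. A positive subanalytic function of one variable $r$, bounded near $0$, is asymptotic to $cr^e$ as $r \to 0^+$ for some $c > 0$ and $e \in \bQ$.

\subsection{Lefschetz Numbers on Singular Spaces}

Let $t$ be a holomorphic function on a complex space $Y$ which is smooth outside $t^{-1}(0)$, and let $p \in t^{-1}(0)$. For each neighborhood $U$ of $p$, pull back the universal cover of $\bC^*$ along $t: U \setminus t^{-1}(0) \to \bC^*$ and take rational cohomology. The direct limit over $U$ is the stalk cohomology of the \textbf{nearby cycles} of $t$ at $p$. We write $\Lambda(Y, t, p)$ for the Lefschetz number of the monodromy on it. This number is $0$ if $t$ vanishes identically near $p$, and $1$ if $Y$ is smooth and $t$ is a submersion at $p$. Components of $Y$ contained in $t^{-1}(0)$ do not affect it.

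\begin{prop}[{A'Campo \cite{AC1, AC2}; see also \cite[Section 6.1]{Dim}}] \label{prop:acampo}
In this setting:
\begin{enumerate}[label=(\roman*)]
\item If $t \in \fm_{Y,p}^2$, then $\Lambda(Y, t, p) = 0$.
\item If $\pi: Y' \to Y$ is proper and an isomorphism outside $t^{-1}(0)$, then
$$\Lambda(Y, t, p) = \int_{\pi^{-1}(p)} \Lambda(Y', t \circ \pi, p') \, d\chi(p').$$
\end{enumerate}
\end{prop}

The integral is that of a constructible function with respect to the Euler characteristic.

\section{Analytic Lemmas} \label{sec:lem}

Throughout, an \textbf{arc} is a real-analytic curve germ parameterized by $s \ge 0$, and orders along an arc are orders of vanishing at $s = 0$.

\subsection{The Size of the Milnor Tube}

We first show that $\kappa(f)$ controls how small $\delta$ must be, relative to $r$, for $\cT_f(r, \delta)$ to be the Milnor fibration.

\begin{lemm} \label{lem:loj}
Let $f$ be a singular germ and $\kappa = \kappa(f)$. Then $|f|^\kappa \le C|\nabla f|^{\kappa+1}$ near the origin, for some constant $C$.
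\end{lemm}

\begin{proof}
Let $\pi: Y \to U$ be the normalized blowup of $J_f$ over a small neighborhood $U$ of the origin, and write $J_f\cO_Y = \cO_Y(-\sum a_E E)$. We may assume that every prime divisor $E$ in this sum meets $\pi^{-1}(0)$ and that $f$ vanishes at every point of $\Sigma_f \cap U$. The cycle $\sum a_E E$ pushes forward under the finite normalization map to the cycle of the projectivized normal cone. Hence $a_E \le \kappa$ for all $E$.

Let $b_E \ge 1$ be the order of $f \circ \pi$ along $E$. At a general point of $E$, choose coordinates on $Y$ with $E = \{y = 0\}$. Then $\partial(f \circ \pi)/\partial y$ has order exactly $b_E - 1$ along $E$, and it lies in $J_f\cO_Y$ by the chain rule. Thus $b_E \ge a_E + 1$, and
$$\kappa b_E \ge \kappa a_E + \kappa \ge (\kappa + 1) a_E.$$
Since $Y$ is normal, $(f \circ \pi)^\kappa$ is a section of $J_f^{\kappa+1}\cO_Y$. The inequality follows because $\pi$ is proper.
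\end{proof}

The next observation will be used twice. Let $x(s)$ be a nonconstant arc with $x(0) = 0$, of order $\alpha$. Let $\xi(s)$ be a covector of order $\beta$ with $\overline{\xi(s)} \in \bC x(s)$ for $s > 0$. Then
\begin{equation} \label{eq:radial}
\textstyle\sum_i \xi_i(s)\, x_i'(s) \quad \text{has order exactly } \alpha + \beta - 1.
\end{equation}
Indeed, its absolute value is $|\xi|\,|x|^{-1}\,|\sum_i \bar x_i x_i'|$. If $x(s) = vs^\alpha + \cdots$, the last sum has leading term $\alpha|v|^2 s^{2\alpha - 1}$.

\begin{lemm} \label{lem:tube}
Let $f$ be a singular germ and $\kappa = \kappa(f)$. There are $\varepsilon, c > 0$ such that the following hold whenever $0 < r \le \varepsilon$ and $0 < |v| < cr^{\kappa+1}$:
\begin{enumerate}[label=(\roman*)]
\item The fiber $f^{-1}(v)$ is smooth in $\bar B_\varepsilon$ and transverse to all spheres about the origin with radius in $[r, \varepsilon]$.
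\item The inclusion $B_r \cap f^{-1}(v) \hookrightarrow B_\varepsilon \cap f^{-1}(v)$ is a homotopy equivalence.
\item The tube $\cT_f(r, |v|)$ is fiber diffeomorphic to the Milnor fibration of $f$.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider an arc with $x(0) = 0$ and $x(s) \in M(f)$ for $s > 0$. Let $\alpha$ and $\beta$ be the orders of $x$ and $\nabla f$ along it. By \eqref{eq:radial}, $f$ has order $\alpha + \beta$. Lemma \ref{lem:loj} gives $\kappa(\alpha + \beta) \ge (\kappa + 1)\beta$, that is, $\beta \le \kappa\alpha$. So $f$ has order at most $(\kappa + 1)\alpha$. By curve selection, there are $\varepsilon, c > 0$ with
$$|f(x)| \ge c|x|^{\kappa+1} \qquad \text{for } x \in M(f) \cap \bar B_\varepsilon.$$
Shrink $\varepsilon$ so that $0$ is the only critical value of $f$ on $\bar B_\varepsilon$ and so that every $r \le \varepsilon$ is small enough to define the Milnor fibration.

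Now (i) is immediate. Part (ii) follows because $|x|$ has no critical values in $[r, \varepsilon]$ on the fiber. By (i) and Ehresmann's theorem, $f|_{B_r}$ is a locally trivial fibration over the whole punctured disk of radius $cr^{\kappa+1}$. Its restrictions to the circles about $0$ are therefore all fiber diffeomorphic, which gives (iii).
\end{proof}

\subsection{Pencils}

In this subsection $f$ and $g$ are singular germs and $k \ge 1$ is an integer such that
\begin{equation} \label{eq:hyp}
J_f + \fm^k \ \text{ and } \ J_g + \fm^k \ \text{ have the same integral closure.}
\end{equation}
Set $f_\tau := (1 - \tau)f + \tau g$ and $\rho(x) := |\nabla f(x)| + |x|^k$. We have no control over the critical loci or the Milnor fibrations of the intermediate germs $f_\tau$. What we can control is their behavior in the region where $|f_\tau|$ is large compared with $|x|^{k+1}$.

\begin{lemm} \label{lem:path}
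There are a polygonal path $K \subset \bC$ from $0$ to $1$ and a constant $C$ such that
$$C^{-1}\rho(x) \le |\nabla f_\tau(x)| + |x|^k \le C\rho(x)$$
for all $\tau \in K$ and all $x$ in a fixed neighborhood of the origin.
\end{lemm}

\begin{proof}
Let $\pi: Y \to U$ be the common normalized blowup of the ideals in \eqref{eq:hyp}, and let $L$ be the invertible ideal that each of them generates on $Y$. The partial derivatives of $f_\tau$ and the monomials of degree $k$ are sections of $L$. The pairs $(y, \tau) \in \pi^{-1}(0) \times \bC$ at which all these sections vanish form a closed analytic set.

Since $\pi^{-1}(0)$ is compact, the image of this set in $\bC$ is closed analytic. It contains neither $0$ nor $1$, so it is discrete, and we can choose $K$ to avoid it. The sections then generate $L$ on a neighborhood of the compact set $\pi^{-1}(0) \times K$. This gives the uniform inequalities.
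\end{proof}

Fix such a path. For small $\varepsilon > 0$, define the bounded semianalytic set
$$Z := \big\{(x, \tau) \in B_\varepsilon \times K \ \big|\ x \in M(f_\tau),\ |f_\tau(x)|^2 \ge |x|^{2k+1}\big\}.$$

\begin{lemm} \label{lem:est}
If $\varepsilon$ is small enough, there is a constant $C$ such that, for all $(x, \tau) \in Z$,
$$\nabla f_\tau(x) \ne 0 \qquad \text{and} \qquad |x|\,|\nabla f_\tau(x)| + |g(x) - f(x)| \le C|f_\tau(x)|.$$
\end{lemm}

\begin{proof}
By curve selection and the compactness of $K$, it is enough to check both assertions along each arc $(x(s), \tau(s))$ which has $x(0) = 0$ and lies in $Z$ for $s > 0$. Let $\alpha$ and $\beta$ be the orders of $x$ and $\rho$ along such an arc.

Both $|\nabla f|$ and $|\nabla g|$ are bounded by a multiple of $\rho$. Integrating along the arc, we see that $f$ and $g$ have order at least $\alpha + \beta$, and hence so does $f_\tau$. The definition of $Z$ now gives $\alpha + \beta \le (k + \frac12)\alpha$, so $\beta < k\alpha$. By Lemma \ref{lem:path}, $\nabla f_\tau$ therefore has order exactly $\beta$. In particular it is nonzero.

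Finally, consider
$$\frac{d}{ds} f_{\tau(s)}(x(s)) = \sum_i \frac{\partial f_\tau}{\partial x_i}\, x_i' + (g - f)\,\tau'.$$
The first term has order exactly $\alpha + \beta - 1$ by \eqref{eq:radial}, and the second has order at least $\alpha + \beta$. So $f_\tau$ has order exactly $\alpha + \beta$. This equals the order of $|x|\,|\nabla f_\tau|$ and is at most that of $g - f$.
\end{proof}

The next lemma says that transversality to spheres can fail in this region only at finitely many scales.

\begin{lemm} \label{lem:scales}
Let $\Delta \subset \mathbb{R}^2$ be the image of $Z$ under $(x, \tau) \mapsto (|x|, |f_\tau(x)|)$. For all real $q$ outside a finite set, $(r, r^q) \notin \Delta$ when $r > 0$ is small enough.
\end{lemm}

\begin{proof}
The set $\Delta$ is bounded and subanalytic, and it lies in $\{(r, \delta) \mid \delta \ge r^{k+1/2} > 0\}$. Over a small interval $0 < r < r_0$ it is therefore a finite union of graphs $\{\delta = \varphi(r)\}$ and bands $\{\varphi_-(r) < \delta < \varphi_+(r)\}$ of positive subanalytic functions. Each of these functions is asymptotic to some $cr^e$. We claim that $\varphi_+/\varphi_-$ is bounded for each band. Granting this, the two edges of each band have the same exponent, and any $q$ different from the finitely many exponents $e$ has the required property.

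Choose a subanalytic section $(r, \delta) \mapsto (x, \tau) \in Z$ over the band. By cell decomposition there is an integer $N$, independent of $r$, with the following property. After removing finitely many points, $(\varphi_-(r), \varphi_+(r))$ is a union of at most $N$ intervals, on each of which every real coordinate of $(x, \tau)$ is a monotone $C^1$ function of $\delta$.

On such an interval, differentiate the identity $|f_\tau(x)| = \delta$ with respect to $\delta$ and apply Lemma \ref{lem:est}:
$$1 \le |\nabla f_\tau(x)|\,|\dot x| + |g(x) - f(x)|\,|\dot\tau| \le C\delta\left(\frac{|\dot x|}{r} + |\dot\tau|\right).$$
The real coordinates of $x/r$ and $\tau$ are monotone and uniformly bounded. So the integral of the last factor over the interval is at most a constant $C'$ independent of $r$. Dividing by $\delta$ and integrating gives $\log(\varphi_+(r)/\varphi_-(r)) \le NCC'$, as claimed.
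\end{proof}

\section{Proof of the Determinacy Theorem} \label{sec:det}

We begin with a comparison of tubes that does not involve $\kappa$.

\begin{prop} \label{prop:compare}
Let $f, g$ be singular germs satisfying \eqref{eq:hyp}. For all but finitely many $q \in (k, k + \frac12)$, and all $r > 0$ small enough relative to $q$, the tubes $\cT_f(r, r^q)$ and $\cT_g(r, r^q)$ are smooth locally trivial fibrations and are fiber diffeomorphic.
\end{prop}

\begin{proof}
By Lemma \ref{lem:scales}, we may assume that $(r, r^q) \notin \Delta$ and $r < \min(\varepsilon, 1)$. Let $\tau \in K$, and let $x \in \bar B_r$ satisfy $|f_\tau(x)| = r^q$. Then $|f_\tau(x)| \ge |x|^{k+1/2}$, so $(x, \tau) \in Z$ as soon as $x \in M(f_\tau)$.

If $\nabla f_\tau(x)$ were zero, then $x$ would lie in $M(f_\tau)$, contradicting Lemma \ref{lem:est}. If $|x| = r$, then $x \notin M(f_\tau)$, because $(r, r^q) \notin \Delta$. Thus all fibers of all the $f_\tau$ over $\partial D_{r^q}$ are smooth in $\bar B_r$ and transverse to its boundary.

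For each segment $K'$ of $K$, it follows that the map
$$\{(x, \tau) \in \bar B_r \times K' \mid |f_\tau(x)| = r^q\} \to K' \times S^1, \qquad (x, \tau) \mapsto (\tau, f_\tau(x)/r^q),$$
is a proper submersion, and that it remains a submersion on $\{|x| = r\}$. By Ehresmann's theorem it is a smooth fiber bundle. Its restrictions over the two ends of $K' \times S^1$ are therefore isomorphic. Passing along the segments of $K$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
An isomorphism between two quotients of $\cO$ lifts to an automorphism of $\cO$ \cite[Lemma I.1.23]{GLS}. So there is an automorphism $\Phi$ with $\Phi(J_f + \fm^k) = J_g + \fm^k$. By the chain rule, $\Phi(J_f) = J_{\Phi(f)}$. Replacing $f$ by $\Phi(f)$ changes neither $\kappa(f)$ nor the Milnor fibration, so we may assume that $J_f + \fm^k = J_g + \fm^k$.

Proposition \ref{prop:compare} now applies to every $q > k$ close enough to $k$. Since $q > k \ge \kappa(f) + 1$, we have $r^q < cr^{\kappa(f)+1}$ for small $r$. By Lemma \ref{lem:tube}, $\cT_f(r, r^q)$ is then the Milnor fibration of $f$. This proves (ii). If $k > \kappa(g)$, the same lemma shows that $\cT_g(r, r^q)$ is the Milnor fibration of $g$, which proves (i).
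\end{proof}

\begin{rmk} \label{rmk:closure}
The proof shows that the isomorphism $A_k(f) \cong A_k(g)$ can be replaced by the weaker hypothesis that \eqref{eq:hyp} holds after a change of coordinates in $f$. Also, $\kappa$ enters only through Lemma \ref{lem:loj}, so it can be replaced by any positive integer for which that inequality holds.
\end{rmk}

\section{Proof of the Monodromy Theorem} \label{sec:mon}

Fix $f$, $j$ and $k$ as in either case of Theorem \ref{thm:mon}. Let $\kappa = \kappa(f)$, $a = \lceil j/k \rceil$ and $b = a - 1$. In both cases
\begin{equation} \label{eq:b}
(\kappa + 1)\, b < j,
\end{equation}
since $kb < j$ always holds and $b = 0$ when $j \le k$. Let $V$ be the affine space of polynomial curves $\gamma(t) = \sum_{i=a}^{j} \gamma_i t^i$ with $\gamma_i \in \bC^{n+1}$, and put
$$X := \{\gamma \in V \mid f(\gamma(t)) \equiv t^j \bmod t^{j+1}\}.$$

For $a = 1$ and polynomial $f$, the next statement is the trace formula of Denef and Loeser \cite{DL}. We need to know that curves of order less than $a$ can be left out, since this is what makes $\fm^k$ invisible.

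\begin{prop} \label{prop:trace}
$\Lambda(T^j) = \chi(X)$.
\end{prop}

\begin{proof}
For $b \le i \le j$ and $\gamma \in V$ of degree at most $i$, consider the hypersurface germ
$$Y_{i,\gamma} := \{(y, t, w) \mid f(\gamma(t) + t^i y) = t^j(1 + w)\} \subset (\bC^{n+1} \times \bC \times \bC, 0).$$
Outside $t = 0$ it is a graph over $(y, t)$, hence smooth. Set $\lambda_i(\gamma) := \Lambda(Y_{i,\gamma}, t, 0)$. For $i = b$, the only such curve is $\gamma = 0$.

\emph{Step 1: $\lambda_b(0) = \Lambda(T^j)$.} Take $\varepsilon, c$ from Lemma \ref{lem:tube}. Consider neighborhoods $U = \{|y| < \varepsilon',\ |t| < \sigma,\ |w| < \eta\}$ with $\varepsilon' \le \varepsilon$ and $\sigma, \eta < 1$, such that
$$2|t|^j < c\,(\varepsilon'|t|^b)^{\kappa+1} \qquad \text{for } 0 < |t| < \sigma.$$
By \eqref{eq:b}, these form a neighborhood basis of the origin. Under the substitution $x = t^b y$, the fiber of $U \cap Y_{b,0}$ over a point $(t, w)$ with $t \ne 0$ becomes
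$$B_{\varepsilon'|t|^b} \cap f^{-1}\big(t^j(1 + w)\big).$$
By Lemma \ref{lem:tube}(i) and Ehresmann's theorem, these fibers form a bundle over $(D_\sigma \setminus 0) \times D_\eta$. By Lemma \ref{lem:tube}(ii), this bundle includes by a fiberwise homotopy equivalence into the pullback of the Milnor fibration in $B_\varepsilon$ along $(t, w) \mapsto t^j(1 + w)$.

These inclusions are compatible with shrinking $U$. The stalk cohomology of the nearby cycles is therefore $H^*(F_f; \bQ)$. A loop of $t$ about $0$ makes $t^j(1 + w)$ wind $j$ times, so the monodromy is $T^j$.

\emph{Step 2: for $b \le i < j$,}
$$\lambda_i(\gamma) = \int_{\bC^{n+1}} \lambda_{i+1}(\gamma + vt^{i+1})\, d\chi(v).$$
Blow up the $w$-axis $\{y = 0,\ t = 0\}$ in the ambient space, and let $Y'$ be the inverse image of $Y_{i,\gamma}$. The map $Y' \to Y_{i,\gamma}$ is proper and an isomorphism outside $t = 0$. Its fiber over the origin is $\bP^{n+1}$, with homogeneous coordinates $[y : t]$.

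At a point $[v : 0]$, the function $t$ is a product of two local coordinates on the blowup. Such points contribute zero by Proposition \ref{prop:acampo}(i). At a point $[v : 1]$, the substitution $y = t(v + y')$ identifies the germ of $Y'$ with $Y_{i+1,\, \gamma + vt^{i+1}}$. The formula follows from Proposition \ref{prop:acampo}(ii).

\emph{Step 3: $\lambda_j$ is the indicator function of $X$.} Since $\nabla f(0) = 0$, we have
$$f(\gamma(t) + t^j y) \equiv f(\gamma(t)) \bmod t^{j+1}.$$
Suppose that $\gamma \in X$. After division by $t^j$, the equation of $Y_{j,\gamma}$ takes the form $w = t\,u(y, t)$ with $u$ holomorphic. This defines a smooth germ on which $t$ is a submersion, so $\lambda_j(\gamma) = 1$.

Suppose instead that $\gamma \notin X$. Then $f(\gamma(t)) - t^j$ has some order $e \le j$, and the equation of $Y_{j,\gamma}$ is $t^e$ times a unit. So $\lambda_j(\gamma) = 0$.

The three steps and Fubini's theorem for the Euler characteristic give
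$$\Lambda(T^j) = \lambda_b(0) = \int_V \lambda_j \, d\chi = \chi(X). \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mon}]
For $\gamma \in V$, let $W(\gamma)$ be the coefficient of $t^j$ in $f(\gamma(t))$. We first show that
\begin{equation} \label{eq:onecoeff}
\chi(X) = \chi(\{\gamma \in V \mid W(\gamma) = 1\}).
\end{equation}
The map $V \to t\bC[t]/(t^{j+1})$ given by $\gamma \mapsto f(\gamma(t))$ is equivariant for the automorphisms of $\bC[t]/(t^{j+1})$. These act transitively on the elements of any given order $e$, so all fibers over such elements are isomorphic. For $e < j$, the elements of order $e$ whose coefficient of $t^j$ is $1$ form a copy of $\bC^* \times \bC^{j-e-1}$, which has Euler characteristic zero. For $e = j$, the only such element is $t^j$. This proves \eqref{eq:onecoeff}.

Since $f \in \fm^2$ and $\gamma$ has order at least $a$, the polynomial $W$ involves only the $\gamma_i$ with $a \le i \le j - a$. We may thus regard it as a function on the affine space
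$$V' := \fm_{R_{j,k}}^{\oplus(n+1)}, \qquad \dim V' = (n+1)(j - 2a + 1),$$
and this does not change the Euler characteristic in \eqref{eq:onecoeff}. If $\gamma_i$ is given weight $i$, then $W$ is weighted homogeneous of degree $j$. Together with Proposition \ref{prop:trace}, this gives $\Lambda(T^j) = \chi(F_W)$.

It remains to identify the critical locus of $W$ on $V'$. Write $\gamma_{i,l}$ for the $l$th coordinate of $\gamma_i$. By the chain rule,
$$\frac{\partial W}{\partial \gamma_{i,l}} = \text{the coefficient of } t^{j-i} \text{ in } \frac{\partial f}{\partial x_l}(\gamma(t)).$$
As $i$ runs from $a$ to $j - a$, so does $j - i$. The series $\frac{\partial f}{\partial x_l}(\gamma(t))$ has no terms of degree less than $a$. So the partial derivatives of $W$ are exactly the equations saying that the homomorphism $\cO \to R_{j,k}$ defined by $\gamma$ kills $J_f$. This homomorphism always kills $\fm^k$, because $ak \ge j > j - a$. Hence
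$$\Sigma_W = \Hom(A_k(f), R_{j,k})$$
as schemes. The theorem follows from Proposition \ref{prop:behrend}, since $\dim V' \equiv (n+1)(j-1) \bmod 2$.
\end{proof}

\section{Consequences} \label{sec:cons}

We first spell out how to pass from the algebra to the fibration.

\begin{coro} \label{cor:rebuild}
Let $f \in \cO$ be a singular germ and $k > \kappa(f)$, and choose any presentation $A_k(f) \cong \cO/I$. Let $P$ be the vector space of polynomials of degree at most $k$ which vanish at the origin and have all their partial derivatives in $I$. Then, for general $h \in P$, for $q > k$ close enough to $k$ and for $r$ small enough, $\cT_h(r, r^q)$ is fiber diffeomorphic to the Milnor fibration of $f$.
\end{coro}

\begin{proof}
As in the proof of Theorem \ref{thm:det}, we may change coordinates in $f$ so that $I = J_f + \fm^k$. For $h \in P$, the equality $J_h + \fm^k = I$ says that the linear map $(\cO/\fm^k)^{\oplus(n+1)} \to I/\fm^k$ given by $\nabla h$ is surjective. This is a Zariski-open condition, and the degree-$k$ Taylor polynomial of $f$ satisfies it.

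Restricting Lemma \ref{lem:loj} to a general line shows that $f$ has multiplicity at most $\kappa(f) + 1 \le k$. So $I \ne \fm^k$, and every such $h$ is a singular germ. Now apply Theorem \ref{thm:det}(ii).
\end{proof}

If the whole critical locus is known, no hypothesis on $\kappa$ is needed.

\begin{coro} \label{cor:scheme}
Two singular germs $f, g \in \cO$ have fiber diffeomorphic Milnor fibrations if any of the following holds:
\begin{enumerate}[label=(\roman*)]
\item The algebras $\cO/J_f$ and $\cO/J_g$, or their completions, are isomorphic.
\item The algebras $\cO/(f, J_f)$ and $\cO/(g, J_g)$, or their completions, are isomorphic.
\item The ideals $J_f$ and $J_g$ have the same integral closure.
\item $f$ and $g$ are homogeneous of the same degree and define hypersurfaces with the same singular subscheme in $\bP^n$.
\end{enumerate}
\end{coro}

\begin{proof}
Choose $k > \max(\kappa(f), \kappa(g))$. Case (i) is then Theorem \ref{thm:det}(i), and case (iii) follows from Remark \ref{rmk:closure}.

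In case (ii), the lifting lemma lets us assume that $(f, J_f) + \fm^k = (g, J_g) + \fm^k$. By Lemma \ref{lem:loj}, a singular germ is integral over its Jacobian ideal. So \eqref{eq:hyp} holds and Remark \ref{rmk:closure} applies again.

In case (iv), $|\nabla f|$ and $|\nabla g|$ are comparable on the unit sphere by compactness, and hence everywhere by homogeneity. So (iii) holds.
\end{proof}

The number of variables matters only up to suspension.

\begin{coro}
Let $f$ and $g$ be singular germs in $n + 1$ and $n + 1 + l$ variables respectively. Suppose that $A_k(f) \cong A_k(g)$ for some $k > \max(\kappa(f), \kappa(g))$. Then the Milnor fibration of $g$ is fiber diffeomorphic to that of $f + z_1^2 + \cdots + z_l^2$.
\end{coro}

\begin{proof}
Adding the squares leaves $A_k$ unchanged. It multiplies the normal cone by $\bC^l$, so it also leaves $\kappa$ unchanged. Apply Theorem \ref{thm:det}(i).
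\end{proof}

\section{Comparison with Existing Techniques} \label{sec:comp}

For isolated singularities and $k > \mu$, the algebra $A_k(f)$ is the whole Milnor algebra. In that case Theorem \ref{thm:det}(i) follows from work of Teissier \cite{Tei}, who showed that the integral closure of the Jacobian ideal determines the equisingularity class. The theorem of Mather and Yau \cite{MY} recovers the analytic type of an isolated hypersurface singularity from its Tjurina algebra. Gaffney and Hauser \cite{GH} extended it to non-isolated singularities, using algebras such as $\cO/(f, \fm J_f)$, which are then infinite-dimensional. The device of joining two germs by a pencil and avoiding its bad members is taken from these works.

The finite determinacy theory of Pellikaan \cite{Pel} and Fern\'andez de Bobadilla \cite{Bob} gives analytic equivalence for germs of finite codimension with respect to a fixed ideal. Our space $P$ is a truncation of Pellikaan's primitive ideal. Theorem \ref{thm:det} is not an analytic determinacy statement in disguise. For instance, the germs
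$$xy(x + y)\big(x + (2 + z)y\big)\big(x + (3 + \varphi(z))y\big), \qquad \varphi \in z\bC\{z\},$$
all have $\kappa = 16$, since their Jacobian ideals have integral closure $(x, y)^4$. Their analytic types record the whole series $\varphi$, up to finite ambiguity, through the cross-ratios of the five factors.

The results of Massey \cite{Mas} and Hof \cite{Hof} on constancy of the fiber apply to families. So do those of Joi\c{t}a, Stockinger and Tib\u{a}r \cite{JST}, who start from a question of Manolescu: is the homology of the Milnor fiber constant in a family with constant Jacobian ideal? They prove constancy of the smooth fiber in a fixed ball, and point out that this need not be the Milnor fiber of each member. Corollary \ref{cor:scheme} settles the holomorphic version of the question for the Milnor fibrations themselves. Brav, Bussi, Dupont, Joyce and Szendr\H{o}i \cite{BBDJS} recover the sheaf of vanishing cycles from a thickening of $\Sigma_f$ together with the restriction of $f$ to it. Our conclusion concerns only the fibration at one point, but it uses no values of $f$ and holds up to diffeomorphism.

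Tubes whose two radii are related by a power go back to the horn neighborhoods of Kuo \cite{Kuo} and to the polar quotients of \cite{Tei}. Lemma \ref{lem:scales} is a version with parameters of the finiteness of characteristic exponents in \cite{KMP}. Lemma \ref{lem:loj} follows the method of \cite{LT}.

Proposition \ref{prop:behrend} already expresses $\chi(F_f)$ in terms of $\Sigma_f$. Theorem \ref{thm:mon} extends this to all iterates of the monodromy by combining it with the idea of Denef and Loeser \cite{DL}. The successive blowups in Proposition \ref{prop:trace} are a form of N\'eron smoothening, which Nicaise and Sebag \cite{NS} used for their trace formula. Jiang \cite{Jia} has recently used the Denef--Loeser formula in the opposite direction, computing $\Lambda(T^j)$ for $j \le 4$ from the Taylor coefficients of $f$ in order to find values of $\nu_{\Sigma_f}$.

\section{Examples} \label{sec:ex}

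\begin{examp} \label{ex:sharp}
Let $n \ge 1$ and $m \ge 2$, and put $g = x_1^2 + \cdots + x_n^2$ and $f = x_0^{m+1} + g$. Then $\kappa(f) = m$, $\kappa(g) = 1$, and $A_m(f) \cong A_m(g) \cong \bC[x_0]/(x_0^m)$. The Milnor fiber of $f$ is a bouquet of $m$ copies of $S^n$, while that of $g$ is homotopy equivalent to $S^{n-1}$. So Theorem \ref{thm:det}(i) fails for $k = \kappa(f)$. Exchanging the two germs shows that its hypothesis on $\kappa(g)$ cannot be dropped.
\end{examp}

\begin{examp}
For the cusp $f = x^2 + y^3$ we have $\kappa = 2$ and $A_3(f) = \bC[y]/(y^2)$. Write $D = \Spec \bC[u]/(u^2)$. Theorem \ref{thm:mon} with $k = 3$ gives:
$$\begin{array}{c|cccccc}
j & 1 & 2 & 3 & 4 & 5 & 6 \\ \hline
\Hom(A_3(f), R_{j,3}) & \mathrm{pt} & \bC & D \times \bC & \bC & \bC^2 & D \times \bC^2 \\
\nu(0) & 1 & -1 & -2 & -1 & 1 & 2 \\
\Lambda(T^j) & 0 & 2 & 3 & 2 & 0 & -1
\end{array}$$
These are the numbers $1 - 2\cos(\pi j/3)$, so we recover the eigenvalues $e^{\pm \pi i/3}$.
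\end{examp}

\begin{examp}
The germ $f = x^3 + xy^2z$ has a one-dimensional, non-reduced critical locus. Here $A_3(f) = \cO/((x^2) + \fm^3)$. The scheme $\Hom(A_3(f), R_{3,3})$ is a double hyperplane in $\bC^6$, so $\nu(0) = -2$ and $\Lambda(T^3) = 3$. The circle action with weights $(1, 1, 0)$ shows that $T^3$ is the identity. Hence $\chi(F_f) = 3$. This agrees with the Betti numbers $1, 1, 3$ found by deformation in \cite[Example 9.1]{Hof}.
\end{examp}

Hof also asked whether flatness of the critical locus, without its normal cone, is enough to preserve the fiber in a family. The last example shows that it is not, even though the isomorphism type of the critical locus determines the fiber. It is the homogenization of a known deformation with constant Tjurina number and nonconstant Milnor number; see \cite{MS}.

\begin{examp}
Let $f_t = z(x^4 + x^2y^2 + ty^4) + y^5$ for small $t$. The only singular point of the quintic $\{f_t = 0\} \subset \bP^2$ is $[0 : 0 : 1]$, where it has the equation $g_t = x^4 + x^2y^2 + ty^4 + y^5$. For $t \ne 0$ this is an ordinary quadruple point, with Milnor and Tjurina numbers both equal to $9$.

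For $t = 0$ the Milnor number is $10$. The Tjurina ideal contains $x^4$, $x^2y^2$ and $y^5$, which are linear combinations of $g_0$, $x\,\partial_x g_0$ and $y\,\partial_y g_0$. It follows that the Tjurina algebra is spanned by
$$1,\ x,\ y,\ x^2,\ xy,\ y^2,\ x^3,\ y^3,\ y^4.$$
By semicontinuity, its dimension is exactly $9$.

The projectivized critical loci of the $f_t$ thus form a finite family of constant length, which is flat. On the other hand, the Milnor fiber of $f_t$ is a five-sheeted cover of the complement of the quintic, and that complement has Euler characteristic $13 - \mu(g_t)$. So $\chi(F_{f_0}) = 15$, while $\chi(F_{f_t}) = 20$ for $t \ne 0$.
\end{examp}

\section{Bibliography}

\begingroup
\renewcommand{\section}[2]{}
\endgroup

\end{document}
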